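\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\title[The non-centered maximal operator]{On the non-centered maximal operator\\ of a general log-concave measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a log-concave measure $\mu$ in $\R^n$, $n\ge2$, we consider the non-centered maximal operator defined by $\mu$ and Euclidean balls. We show that it is bounded on $L^p(\mu)$ for $p>2-2/n$, uniformly in $\mu$, and that this range is sharp. For Gaussian measures and for the exponential measure, all $p>1$ are allowed. The latter fact settles a problem left open for $n\ge5$ by Nowak, Sasso, Sj\"ogren and Stempak. We also deduce $L^p$ estimates for the Bergman projection of a general convex tube domain. The main proof is an adaptation of the method of forbidden zones.
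\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to find the exponents $p$ for which the non-centered Hardy--Littlewood maximal theorem holds for all log-concave measures. No symmetry, smoothness or doubling will be assumed.

Let $n\ge2$, and let $\phi:\R^n\to(-\infty,+\infty]$ be a convex function which is finite in some nonempty open set. Our basic measure is
\[
d\mu(x)=e^{-\phi(x)}\,dx,
\]
and its total mass may be infinite. Examples are the Gaussian measures and the restriction of Lebesgue measure to any open convex set. The operator to be studied is
\[
M_\mu f(x)=\sup_{B\ni x}\frac1{\mu(B)}\int_B|f|\,d\mu,
\]
where $B$ runs over the open Euclidean balls of positive measure that contain $x$.

\begin{theorem}\label{main}
If $p>2-2/n$, then $M_\mu$ is bounded on $L^p(\mu)$, and its norm is at most a constant depending only on $n$ and $p$. If $1\le p\le2-2/n$, it is unbounded when $\mu$ is the uniform measure in a truncated circular cone.
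\end{theorem}

Thus the $L^2$ estimate is always true, and in the plane so is the $L^p$ estimate for each $p>1$. For two classes of measures, the full range persists in every dimension.

\begin{theorem}\label{special}
The operator $M_\mu$ is bounded on $L^p(\mu)$ for all $p>1$ in the following cases:
\begin{enumerate}
\item[(i)] $\phi$ is the maximum of finitely many affine functions in a convex polyhedron, possibly $\R^n$, and equals $+\infty$ outside it;
\item[(ii)] $\mu$ is a Gaussian measure with any positive definite covariance.
\end{enumerate}
\end{theorem}

Case (i) contains the exponential measure $e^{-|x_1|-\dots-|x_n|}\,dx$. Case (ii) contains the invariant measures of the Ornstein--Uhlenbeck semigroups in \cite{CCS}.

\medskip

Let us recall what was known. The centered maximal operator is of weak type $(1,1)$ for every Radon measure, by Besicovitch's lemma, and the same is true of the non-centered one on the line. In 1983, Sj\"ogren \cite{S1} showed that $M_\mu$ is not of weak type $(1,1)$ for the Gaussian measure in the plane. Vargas \cite{V} later characterized the radial measures of full support for which the weak type holds. The $L^p$ boundedness for the standard Gaussian measure and $p>1$ is due to Forzani, Scotto, Sj\"ogren and Urbina \cite{FSSU}. Sj\"ogren and Soria \cite{SS} sharpened this and extended it to a class of radial measures.

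Outside the radial setting, the closest work is that of Nowak, Sasso, Sj\"ogren and Stempak \cite{NSSS} on the exponential measure. They proved the $L^p$ estimate for $p>1$ in all dimensions when the balls are replaced by cubes or $\ell^1$ balls. For Euclidean balls they obtained it when $n\le4$, leaving the higher dimensions open. Theorem~\ref{special}\,(i) removes this restriction. We know of no earlier $L^p$ result for general log-concave measures.

\medskip

Our proof of Theorem \ref{main} follows the scheme of forbidden zones, which originates in \cite{S2}, in the form given to it by Casarino, Ciatti and Sj\"ogren \cite[Section 8]{CCS}. There the operator is split into dyadic pieces. For each piece, a recursive choice of extremal points produces disjoint balls carrying the mass of $f$, together with much larger tubes covering the level set. The resulting loss is absorbed by a Gaussian factor, so its size is unimportant.

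In our situation the balls are replaced by Macbeath regions, and the zones are unions of caps of a convex set. The piece with parameter $V$ comes with a factor which is only about $V^{-1}$, so the loss has to be determined precisely. Up to logarithms it is $V^{2-2/n}$, and this explains the critical exponent.

Some other ideas are borrowed. Slicing along the level sets of the density is used in \cite{NSSS}. The comparison between caps and Macbeath regions comes from \cite{Mac,ELR,BL}. Caps were counted simultaneously in a convex body and in its polar by Arya, Arya, da Fonseca and Mount \cite{AAFM}.

\medskip

Theorem \ref{main} has a consequence in complex analysis. Let $\Omega\subset\R^n$ be open and convex, and let $K(z,w)$ be the Bergman kernel of the tube $T_\Omega=\R^n+i\Omega$. We denote by $P^+$ the integral operator with kernel $|K(z,w)|$. It dominates the Bergman projection.

\begin{theorem}\label{bergman}
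Assume that $\Omega$ contains no line. Then $P^+$ and the Bergman projection are bounded on $L^p(T_\Omega)$ for
\[
\frac{2n-2}{n}<p<\frac{2n-2}{n-2},
\]
with bounds depending only on $n$ and $p$. For $n=2$ the range is $1<p<\infty$.
\end{theorem}

B\'ekoll\'e and Bonami \cite{BB} proved that this is the exact range for $P^+$ when $\Omega$ is the circular cone, so that cone is the worst possible base. Later work has dealt with symmetric and homogeneous cones, see \cite{BBGR,NT}. For the projection itself, we do not claim that our range is optimal.

\medskip

The paper is arranged in the following way. Macbeath regions are introduced in Section \ref{s:mac}, and Section \ref{s:aux} compares them with caps and balls. In Section \ref{s:geo} we define the forbidden zones and estimate their size. Section \ref{s:red} reduces the problem to Lebesgue measure in a convex set. Theorems \ref{special}, \ref{main} and \ref{bergman} are then proved in Sections \ref{s:special}, \ref{s:general} and \ref{s:berg}, respectively.

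\medskip

The letters $c>0$ and $C<\infty$ stand for constants that may change from line to line. Unless otherwise stated, they depend only on $n$ and, in $L^p$ estimates, on $p$. We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ if $a\lesssim b\lesssim a$. Lebesgue measure is denoted by $|\cdot|$, and throughout
\[
q=2-\frac2n .
\]

\section{Macbeath regions}\label{s:mac}

From now on, $\Omega$ is a nonempty open convex subset of $\R^n$. For $y\in\Omega$ and $r>0$, set
\[
N(y)=\{u\in\R^n:\ y\pm u\in\Omega\},\qquad N_r(y)=N(y)\cap B(0,r).
\]
These sets are open, convex and symmetric, and $y+N(y)$ is the Macbeath region of $y$. When another convex set $S$ plays the role of $\Omega$, we write $N^S(y)$. Further, let
\[
v(y)=|N(y)|,\qquad v_r(y)=|N_r(y)|,\qquad E_r(y)=y+\tfrac1{10}N_r(y).
\]
Observe that $v_r\le v_{Ar}\le A^nv_r$ for $A\ge1$.

\begin{lemma}\label{mac}
Let $x,y\in\Omega$ and $r,t>0$.
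\begin{enumerate}
\item[(i)] If $t<1$, then $N((1-t)x+ty)\supset(1-t)N(x)+tN(y)$.
\item[(ii)] If $x-y\in tN(y)$, then $N(x)\subset(1+t)N(y)$. If in addition $t<1$, then $(1-t)N(y)\subset N(x)$.
\item[(iii)] If $y'-y\in\frac12N(y)$, then
\[
v_r(y')\simeq v_r(y)\qquad\text{and}\qquad v_r\Big(\frac{x+y'}2\Big)\simeq v_r\Big(\frac{x+y}2\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate from convexity. In (ii), the point $w=y-(x-y)/t$ is in $\Omega$, and $y=(x+tw)/(1+t)$. So (i) gives the first inclusion. The second holds because $x+(1-t)N(y)\subset y+N(y)\subset\Omega$.

For (iii), put $m=(x+y)/2$ and $m'=(x+y')/2$. By (i), we have $m'-m\in\frac14N(y)\subset\frac12N(m)$. Now apply (ii) to both pairs of points.
\end{proof}

Part (ii) also shows that $v_r$ is continuous in $\Omega$.

\section{Auxiliary facts about convex sets}\label{s:aux}

We shall use the following standard facts, in which $D$ is a bounded convex set with nonempty interior.

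\begin{enumerate}
\item[(F1)] By John's theorem, some affine image of $D$ lies between $B(0,1)$ and the closure of $B(0,n)$. If $D=-D$, there is a centered ellipsoid $\mathcal E$ with $\mathcal E\subset D\subset n\mathcal E$. If its semi-axes are $a_1\le\dots\le a_n$, then $|D\cap B(0,s)|\simeq\prod_i\min(a_i,s)$ for all $s>0$.
\item[(F2)] If $b$ is the barycenter of $D$ and $D$ is open, then $b-(D-b)/n\subset D$.
\item[(F3)] The set $\{\xi:|\ip\xi u|\le1\text{ for all }u\in D-D\}$ has measure $\simeq1/|D|$.
\item[(F4)] If $D=-D$ and $u\notin tD$, the convex hull of $D\cup\{u\}$ has measure $\gtrsim t|D|$.
\item[(F5)] If $D\subset B(0,R)$, then $|\{x\in D:\dist(x,\partial D)\le\delta\}|\lesssim\delta R^{n-1}$.
\item[(F6)] Let $\Xi\subset\R^n$ be a compact spanning set, and choose $\xi_1,\dots,\xi_n\in\Xi$ with $|\det(\xi_1,\dots,\xi_n)|$ maximal. By Cramer's rule, each $\xi\in\Xi$ equals $\sum c_i\xi_i$ with $|c_i|\le1$. With $\Pi=\{u:\max_i|\ip{\xi_i}u|<1\}$, it follows that
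\[
\tfrac1n\Pi\subset\{u:|\ip\xi u|<1\text{ for all }\xi\in\Xi\}\subset\Pi .
\]
\end{enumerate}

Our first lemma places each point in a cap which is not much larger than its Macbeath region.

\begin{lemma}\label{cap}
Assume that $\Omega$ contains no line, and let $z\in\Omega$. There is a nonconstant affine function $\ell_z$, positive in $\Omega$, such that $\ell_z(z)=1$ and
\[
|\{w\in\Omega:\ell_z(w)<A\}|\lesssim A^n\,v(z),\qquad A\ge1 .
\]
Moreover, the polar set $(\Omega-z)^\circ=\{\xi:\ip\xi{w-z}\le1\text{ for all }w\in\Omega\}$ has measure $\lesssim1/v(z)$.
\end{lemma}

\begin{proof}
The polar set is compact and spans $\R^n$. Applying (F6) to it, we get $\frac1n\Pi\subset N(z)\subset\Pi$, and also $|(\Omega-z)^\circ|\lesssim|\det(\xi_1,\dots,\xi_n)|\simeq1/|\Pi|$. Define
\[
\ell_z(w)=\frac1n\sum_{i=1}^n\big(1-\ip{\xi_i}{w-z}\big).
\]
Each term is positive in $\Omega$. Hence $w\in\Omega$ and $\ell_z(w)<A$ imply $w-z\in nA\Pi$.
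\end{proof}

Next, consider a ball $B$ that meets $\Omega$. Let $x_B$ be its center and $x_0$ the point of $\overline\Omega$ nearest to $x_B$. We write
\[
\psi(w)=|w-x_B|^2-|x_0-x_B|^2=|w-x_0|^2+\lambda(w),
\]
where $\lambda(w)=2\ip{w-x_0}{x_0-x_B}$. The choice of $x_0$ makes the affine function $\lambda$ nonnegative in $\Omega$. For some $\rho>0$, the set $S=B\cap\Omega$ is the member with $A=1$ of the family
\[
S^{(A)}=\{w\in\Omega:\psi(w)<A\rho^2\}.
\]
Each $S^{(A)}$ is the intersection of $\Omega$ with a ball, and $S^{(A)}\subset B(x_0,\sqrt A\,\rho)$.

\begin{lemma}\label{ball}
With this notation,
\begin{enumerate}
\item[(i)] $|S^{(A)}|\le A^n|S|$ for $A\ge1$;
\item[(ii)] $v_\rho(y)\lesssim|S|$ for $y\in S^{(2)}$;
\item[(iii)] $E_\rho(y)\subset S^{(2)}$ for $y\in S^{(3/2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\psi$ is convex and $\psi(x_0)=0$, we have $S^{(A)}\subset x_0+A(S-x_0)$, which gives (i).

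Let $y\in S^{(2)}$ and $u\in N_\rho(y)$. Then $\lambda(y+u)=2\lambda(y)-\lambda(y-u)\le2\lambda(y)$, and so
\[
\psi(y+u)\le2\psi(y)+2\rho^2<6\rho^2 .
\]
Thus $y+N_\rho(y)\subset S^{(6)}$, and (ii) follows. If $y\in S^{(3/2)}$, convexity gives $\psi(y+u/10)<\big(\frac9{10}\cdot\frac32+\frac6{10}\big)\rho^2<2\rho^2$.
\end{proof}

\section{The geometry of the zones}\label{s:geo}

In this section $\Omega$ is bounded.

\subsection{The measure of a union of caps}

The exponent $q$ appears when an estimate in $\Omega$ is balanced against one in the polar set.

\begin{lemma}\label{union}
Assume that $B(0,1)\subset\Omega$, and let $W\ge1$. Put $\Gamma_\xi=\{w\in\Omega:\ip\xi w<1\}$. Let $\Xi$ be a set of vectors $\xi$ such that
\[
|\xi|\ge\frac1{2n},\qquad\ip\xi\cdot>-4\ \text{ in }\Omega,\qquad|\Gamma_\xi|\le W .
\]
Then $\big|\bigcup_{\xi\in\Xi}\Gamma_\xi\big|\lesssim W^q$.
\end{lemma}

\begin{proof}
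For $R=1,2,4,\dots$, let $X_R$ be the part of the union where $R\le|x|<2R$. It is enough to verify that
\begin{equation}\label{twobounds}
|X_R|\lesssim\min\big(R^{n-1},\,W^2/R\big).
\end{equation}
Indeed, the two bounds agree when $R=W^{2/n}$, and their minimum sums over $R$ to at most $CW^q$.

If $x\in\Gamma_\xi$, then $x-5\xi/|\xi|^2\notin\Omega$, so that $\dist(x,\partial\Omega)\le10n$. The first bound in \eqref{twobounds} now follows from (F5), applied to $\Omega\cap B(0,2R)$.

For the second bound, we keep only those $\xi\in\Xi$ for which $\Gamma_\xi$ meets $X_R$. Define
\[
D_\xi=\{\eta:\ |\ip{\eta-\xi}w|\le1/2\text{ for all }w\in\Gamma_\xi\}.
\]
Since $0\in\Gamma_\xi$, (F3) shows that $|D_\xi|\gtrsim1/W$. For $\eta\in D_\xi$ and $w\in\Omega$, we have
\begin{align}
-9/2<\ip\eta w&<3/2&&\text{if }w\in\Gamma_\xi,\label{in}\\
\ip\eta w&\ge\ip\xi w/2&&\text{if }w\notin\Gamma_\xi.\label{out}
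\end{align}
Here \eqref{out} holds because $w/\ip\xi w$ lies in the closure of $\Gamma_\xi$. Hence $D_\xi$ is contained in the convex set
\[
\Omega^*=\{\eta:\ip\eta w\ge-5\text{ for all }w\in\Omega\}\subset B(0,6).
\]
Take $x\in\Gamma_\xi$ with $|x|\ge R$. By \eqref{in}, $\eta-7x/|x|^2\notin\Omega^*$ for each $\eta\in D_\xi$. So $D_\xi$ lies within the distance $7/R$ of $\partial\Omega^*$. In view of (F5), a maximal family of pairwise disjoint sets $D_{\xi_i}$ has at most $CW/R$ members.

Any $D_\xi$ has a point $\eta$ in common with some $D_{\xi_i}$. If $w\in\Gamma_\xi$, then \eqref{in} for $\xi$ and \eqref{out} for $\xi_i$ imply $\ip{\xi_i}w<3$. Thus $\Gamma_\xi\subset3\Gamma_{\xi_i}$, and we conclude that $|X_R|\lesssim W^2/R$.
\end{proof}

\subsection{The measure of a shadow}

For $y\in\Omega$, $r>0$ and $V\ge2$, we call the open set
\[
\U_r(y,V)=\Big\{x\in\Omega:\ |x-y|<4r,\ \ v_r\Big(\frac{x+y}2\Big)<V\,v_r(y)\Big\}
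\]
a shadow of $y$. It increases with $V$.

\begin{lemma}\label{shadow}
One has $|\U_r(y,V)|\lesssim V^q\,(\log V)\,v_r(y)$.
\end{lemma}

\begin{proof}
It suffices to prove that every bounded $\Omega$ satisfies
\begin{equation}\label{untrunc}
\Big|\Big\{x\in\Omega:v\Big(\frac{x+y}2\Big)<V\,v(y)\Big\}\Big|\lesssim V^q\,(\log V)\,v(y).
\end{equation}
Indeed, with $\Omega'=\Omega\cap B(y,4r)$ one has $N^{\Omega'}(y)=N_{4r}(y)$ and $N^{\Omega'}(m)\subset N_{4r}(m)$ for $m\in\Omega'$. The lemma then follows from \eqref{untrunc} for $\Omega'$ and $4^nV$.

Since \eqref{untrunc} is affine invariant, we may take $y=0$ and $B(0,1)\subset N(0)\subset B(0,n)$. Let $x$ be in the set considered, and put $\ell=\frac12\ell_{x/2}$, with the notation of Lemma \ref{cap}. Then $\ell>0$ in $\Omega$ and $\ell(0)+\ell(x)=1$. Thus
\begin{equation}\label{ell}
\ell(0)<1,\qquad\ell(x)<1,\qquad|\{w\in\Omega:\ell(w)<5\}|\lesssim V .
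\end{equation}
If $\ell<2$ in all of $\Omega$, then $|\Omega|\lesssim V$ and \eqref{untrunc} is clear. So we exclude this case.

Write $\Omega(t)=\Omega\cap B(0,t)$. In $\Omega(1)=B(0,1)$ we have $\ell(w)=2\ell(0)-\ell(-w)<2$. Let $t\ge2$ be the least power of $2$ such that $\ell\ge2$ somewhere in $\Omega(t)$. Then $\ell(w)=2\ell(w/2)-\ell(0)<4$ for $w\in\Omega(t)$. As $\Omega(t)$ contains $B(0,1)$ and a point of norm at least $t/2$, we obtain
\[
t\lesssim|\Omega(t)|\lesssim V .
\]
Hence there are at most $C\log V$ possible values of $t$.

We fix $t$ and consider the points $x$ that give rise to it. Choose new affine coordinates in which $\Omega(t)$ lies between $B(0,1)$ and $B(0,n)$. In these coordinates $\ell=\ell_0+\ip\xi\cdot$ with $0<\ell_0<4$, and so $\ip\xi\cdot>-4$ in $\Omega$. The oscillation of $\ell$ in $\Omega(t)$ exceeds $1$, which forces $|\xi|\ge1/(2n)$. By \eqref{ell}, $x\in\Gamma_\xi\subset\{\ell<5\}$. Lemma \ref{union} therefore applies with $W=CV/|\Omega(t)|$. In the original coordinates, our points $x$ form a set of measure at most
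\[
C\,|\Omega(t)|\,\big(V/|\Omega(t)|\big)^q\lesssim V^q .
\]
Summing in $t$, we get \eqref{untrunc}.
\end{proof}

\subsection{The measure of a forbidden zone}

The forbidden zone associated with $y$, $r$ and $V$ is the open set
\[
\cZ_r(y,V)=\bigcup\big\{\U_{r'}(y',V):\ y'\in\Omega,\ \ 0<r'\le r,\ \ E_{r'}(y')\cap E_r(y)\ne\emptyset\big\}.
\]
Infinitely many dyadic scales $r'$ occur here, but it turns out that only $C\log V$ of them matter.

\begin{proposition}\label{zone}
One has $|\cZ_r(y,V)|\lesssim V^q\,(\log V)^2\,v_r(y)$.
\end{proposition}

\begin{proof}
Let $\mathcal E\subset N(y)\subset n\mathcal E$ be as in (F1), with semi-axes $a_1\le\dots\le a_n$, and set
\[
F=y+\big(\tfrac13N(y)\cap B(0,5r)\big).
\]
We claim that there is a set $\mathcal S\subset(0,2r)$ with at most $C\log V$ elements such that
\begin{equation}\label{fewscales}
\cZ_r(y,V)\subset F\cup\bigcup_{s\in\mathcal S}\ \bigcup_{y''\in F}\U_s(y'',CV).
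\end{equation}

Let $x\in\U_{r'}(y',V)$, where $r'\le r$ and $E_{r'}(y')$ meets $E_r(y)$. Lemma \ref{mac}\,(ii), used at a common point, gives $N(y')\subset\frac{11}9N(y)$. Hence
\[
y'-y\in\tfrac14N_r(y)\qquad\text{and}\qquad\tfrac34N(y)\subset N(y')\subset\tfrac54N(y).
\]
Put $m=(x+y')/2$ and $u=x-y'$. Then $u/2\in N(m)$ and $N(y')\subset2N(m)$. So the convex set $4N_{r'}(m)$ contains both $u$ and $N_{r'}(y')$, and its measure is at most $4^nVv_{r'}(y')$. From (F4) we conclude that $u\in C_1V\mathcal E$, for some $C_1=C_1(n)\ge1$.

Let $j$ be the number of indices $i$ with $a_i<100r'$. Write $u=u_1+u_2$, where $u_1$ is in the span of the first $j$ axes of $\mathcal E$ and $u_2$ in that of the others. Since $|u_2|<4r'$, we have $u_2\in\frac1{25}\mathcal E$. Thus the point $y''=y'+u_2$ satisfies
\[
y''\in F,\qquad y''-y'\in\tfrac12N(y'),\qquad x-y''=u_1 .
\]
If $j=0$, then $x=y''\in F$.

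If $j\ge1$, then $|u_1|\le C_1Va_j$. Let $s$ be the least number in $2^{\mathbb Z}$ with $s\ge\min(r',C_1Va_j)$. Then
\[
|x-y''|<4s,\qquad s<2r',\qquad a_j/100\le s\le2C_1Va_j .
\]
The last condition confines $s$ to a set of at most $C\log V$ numbers, which depends only on $y$ and $V$. Those less than $2r$ form $\mathcal S$.

To see that $x\in\U_s(y'',CV)$, let $b_i$ and $b_i'$ be the increasingly ordered semi-axes that (F1) associates with $N(m)$ and $N(y')$, respectively. Since $N(y')\subset2N(m)$, the min-max principle gives $b_i'\lesssim b_i$. When $b'\le b$, the quotient $\min(b,s)/\min(b',s)$ is nondecreasing in $s$. Together with Lemma \ref{mac}\,(iii), this yields
\[
\frac{v_s((x+y'')/2)}{v_s(y'')}\simeq\frac{v_s(m)}{v_s(y')}\simeq\prod_i\frac{\min(b_i,s)}{\min(b_i',s)}\lesssim\frac{v_{r'}(m)}{v_{r'}(y')}<V .
\]
The claim \eqref{fewscales} is proved.

Now fix $s\in\mathcal S$, and take a maximal set of points $y_i\in F$ for which the sets $y_i+\frac1{10}N_s(y)$ are pairwise disjoint. These sets lie in $y+N_{6r}(y)$, so their number is at most $Cv_r(y)/v_s(y)$. For each $y''\in F$, there is an $i$ with
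\[
y''-y_i\in\tfrac15N_s(y)\subset\tfrac12N(y_i).
\]
Lemma \ref{mac}\,(iii) then shows that $\U_s(y'',CV)\subset\U_{2s}(y_i,CV)$, with a larger $C$ on the right. By Lemma \ref{shadow}, the latter set has measure at most $CV^q(\log V)\,v_s(y)$. We sum in $i$ and $s$ and observe that $|F|\lesssim v_r(y)$, to complete the proof.
\end{proof}

\section{Some reductions}\label{s:red}

Let $\M_\Omega$ denote the operator $M_\mu$ when $\mu$ is Lebesgue measure in $\Omega$, that is,
\[
\M_\Omega f(x)=\sup_{B\ni x}\frac1{|B\cap\Omega|}\int_{B\cap\Omega}|f(y)|\,dy,\qquad x\in\Omega .
\]
We make three remarks.

\begin{enumerate}
\item We may assume that $f$ is a nonnegative Borel function, and that $p<\infty$.
\item In estimates that are uniform in $\Omega$, we may assume that $\Omega$ is bounded. Indeed, $\M_\Omega f\le\liminf_{R\to\infty}\M_{\Omega\cap B(0,R)}f$, and Fatou's lemma applies.
\item An open half-space $H$ is an increasing union of balls. If $x\in H\cap\Omega$ and $|H\cap\Omega|<\infty$, then $\M_\Omega f(x)$ is therefore at least the mean of $f$ over $H\cap\Omega$.
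\end{enumerate}

For a general $\mu$, let $O$ be the interior of $\{\phi<\infty\}$. This set carries $\mu$. The sets $\Omega_j=\{x\in O:\phi(x)<j\}$, $j\in\mathbb Z$, are open and convex.

\begin{proposition}\label{levels}
Let $1<p<\infty$. If $\M_{\Omega_j}$ has norm at most $L$ on $L^p(\Omega_j,dx)$ for every nonempty $\Omega_j$, then $M_\mu$ has norm at most $CL$ on $L^p(\mu)$.
\end{proposition}

\begin{proof}
Put $A_i=\Omega_i\setminus\Omega_{i-1}$ and $f_i=f\chi_{A_i}$. Given a ball $B$ that meets $O$, let $m$ be the integer with $m-2\le\inf_{B\cap O}\phi<m-1$, and take $x_0\in B\cap\Omega_{m-1}$. For $l\ge m$, convexity shows that the dilation about $x_0$ with factor $1/(l-m+1)$ maps $B\cap\Omega_l$ into $B\cap\Omega_m$. Hence
\[
|B\cap\Omega_l|\le(l-m+1)^n\,|B\cap\Omega_m|\le(l-m+1)^n\,e^m\mu(B).
\]

Let $x\in B\cap A_j$, and suppose that $A_i$ meets $B$. Then $m\le\min(i,j)+1$. With $l=\max(i,j)+1$, we get
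\begin{align*}
\frac1{\mu(B)}\int_Bf_i\,d\mu&\lesssim e^{m-i}\,(l-m+1)^n\,\M_{\Omega_l}f_i(x)\\
&\lesssim e^{-(i-j)_+}\,(1+|i-j|)^n\,\M_{\Omega_l}f_i(x).
\end{align*}
The last expression does not depend on $B$. Summing in $i$, we obtain
\[
\|M_\mu f\|_{L^p(A_j,\mu)}\lesssim L\sum_ie^{-(i-j)_++(i-j)/p}\,(1+|i-j|)^n\,\|f_i\|_{L^p(\mu)} .
\]
This is a convolution in $\mathbb Z$ with a summable sequence, and Young's inequality in $\ell^p$ ends the proof.
\end{proof}

\section{The case of polyhedra and ellipsoids}\label{s:special}

Here we prove Theorem \ref{special}. In case (i), the $\Omega_j$ are polyhedra with a bounded number of faces. In case (ii), they are dilates of one ellipsoid, and dilations do not change the norm of $\M_\Omega$. Because of Proposition \ref{levels}, the following result is all we need.

\begin{proposition}
Let $p>1$. If $\Omega$ is an intersection of $k$ open half-spaces, then $\M_\Omega$ is bounded on $L^p$, with a bound depending only on $n$, $p$ and $k$. It is also bounded on $L^p$ if $\Omega$ is an ellipsoid.
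\end{proposition}

\begin{proof}
Let $S=B\cap\Omega$ and $\rho$ be as in Lemma \ref{ball}, and let $z$ be the barycenter of $S$. By (F2) and Lemma \ref{ball}\,(ii),
\begin{equation}\label{engulf}
S\subset z+nN_\rho(z),\qquad v_\rho(z)\lesssim|S| .
\end{equation}

Assume first that $\Omega=\{w:\ip{\nu_i}w>c_i,\ 1\le i\le k\}$. Then
\[
N(z)=\{u:|\ip{\nu_i}u|<\ip{\nu_i}z-c_i,\ 1\le i\le k\}.
\]
We intersect this set with the cube $(-\rho,\rho)^n$ and apply (F6). Then \eqref{engulf} shows that $S$ lies in a parallelepiped of measure at most $C|S|$, whose face normals are among the $\nu_i$ and the coordinate vectors. There are at most $\binom{k+n}n$ choices of normals. For each choice, a linear change of variables turns the corresponding maximal operator into the strong maximal operator. This is bounded on $L^p$, being dominated by a product of one-dimensional maximal operators.

Next, let $\Omega$ be an ellipsoid, and allow the constants to depend on it. After an affine change of variables in \eqref{engulf}, it is enough to treat the means
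\[
\frac1{v_\rho(z)}\int_Gf,\qquad G=\Omega\cap(z+CN_\rho(z)),
\]
with $\Omega=B(0,1)$, taking the supremum over those $G$ that contain $x$. Now $u\in N(z)$ if and only if $|u|^2+2|\ip zu|<1-|z|^2$. Put $\delta=1-|z|$, and let
\[
a=\min(\rho,\sqrt\delta),\qquad b=\min(\rho,\delta).
\]
Then $v_\rho(z)\simeq a^{n-1}b$ and $G\subset B(z,Ca)$.

If $\delta\ge c$, then $a\simeq b$, and the mean is controlled by the ordinary Hardy--Littlewood maximal function. If $\delta<c$ and $c$ is small, each $w\in G$ satisfies
\[
\tfrac12<|w|<1,\qquad\big||w|-|z|\big|\lesssim b,\qquad\Big|\frac w{|w|}-\frac z{|z|}\Big|\lesssim a .
\]
The mean is then controlled, in polar coordinates, by the product of the Hardy--Littlewood maximal operators on the interval $(\frac12,1)$ and on the unit sphere.
\end{proof}

\section{The general case}\label{s:general}

Let $\Omega$ be bounded. For $V\ge2$ and $g\ge0$, we introduce the operator
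\[
\cN_Vg(x)=\sup\Big\{\frac1{|E_r(y)|}\int_{E_r(y)}g\ :\ y\in\Omega,\ r>0,\ x\in\U_r(y,V)\Big\},
\]
with $\sup\emptyset=0$. Notice that the set over which we integrate may be far from $x$.

\begin{proposition}\label{weak}
For all $\alpha>0$,
\[
|\{x\in\Omega:\cN_Vg(x)>\alpha\}|\lesssim\frac{V^q(\log V)^2}\alpha\int_\Omega g .
\]
\end{proposition}

\begin{proof}
The level set is the union of the open sets $\U_r(y,V)$ over those pairs $(y,r)$ for which
\begin{equation}\label{good}
\int_{E_r(y)}g>\alpha\,|E_r(y)| .
\end{equation}
Take a compact subset of it, and a finite family of such pairs whose shadows cover this subset.

We select pairs $(y^{(i)},r_i)$ from the family by recursion, writing $E^{(i)}=E_{r_i}(y^{(i)})$ and $\cZ^{(i)}=\cZ_{r_i}(y^{(i)},V)$. At step $i$, consider the pairs whose shadows are not contained in $\bigcup_{i'<i}\cZ^{(i')}$. If there are none, we stop. Otherwise, we choose one for which $r$ is maximal. Since $\cZ^{(i)}$ contains the shadow of the chosen pair, the recursion stops after finitely many steps. The zones then cover the compact set.

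The sets $E^{(i)}$ are pairwise disjoint. Indeed, if $i'<i$, then $r_i\le r_{i'}$. Should $E^{(i)}$ meet $E^{(i')}$, the shadow $\U_{r_i}(y^{(i)},V)$ would lie in $\cZ^{(i')}$, contrary to our choice.

Finally, Proposition \ref{zone} and \eqref{good} give
\[
|\cZ^{(i)}|\lesssim\frac{V^q(\log V)^2}\alpha\int_{E^{(i)}}g ,
\]
and it only remains to sum in $i$.
\end{proof}

Since $\cN_V$ is a contraction on $L^\infty$, the Marcinkiewicz theorem implies
\begin{equation}\label{NVp}
\|\cN_Vg\|_p\lesssim\big(V^q(\log V)^2\big)^{1/p}\,\|g\|_p,\qquad p>1 .
\end{equation}

To pass from $\cN_V$ to $\M_\Omega$, we slice by horizontal hyperplanes. For $D\subset\R^n$ and $s\in\R$, write $D_{[s]}=\{w'\in\R^{n-1}:(w',s)\in D\}$. Given $f\ge0$, define
\begin{equation}\label{defg}
g(w',s)=\M_{\Omega_{[s]}}\big[f(\cdot,s)\big](w'),\qquad(w',s)\in\Omega .
\end{equation}
This function is measurable, since balls with rational centers and radii suffice in the supremum.

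\begin{lemma}\label{slice}
For all $x\in\Omega$,
\[
\M_\Omega f(x)\lesssim\sum_{k=1}^\infty k\,2^{-k}\,\cN_{2^k}g(x).
\]
\end{lemma}

\begin{proof}
Let $x\in S=B\cap\Omega$. We use the notation of Lemma \ref{ball} and set $T=S^{(2)}$. Let $J\subset I$ be the projections of $S$ and $T$ on the last coordinate axis, and put $\delta(s)=\dist(s,\partial I)$.

Fix $s\in J$ and write $\delta=\delta(s)$. We choose three points with last coordinate $s$. The first is any such point $w\in S$. The second is the barycenter $b$ of the slice $T_{[s]}\times\{s\}$. The third is $z=(z_++z_-)/2$, where $z_\pm\in T$ have last coordinates $s\pm\delta/2$. Define
\[
y=\frac w2+\frac b4+\frac z4,\qquad E=E_\rho(y).
\]
Then $y\in S^{(3/2)}$, so that $E\subset T$ by Lemma \ref{ball}\,(iii).

By (F2), $N^T(b)$ contains the horizontal set $H=\frac1n\big(T_{[s]}\times\{s\}-b\big)$. Moreover, $N^T(z)$ contains $\theta e$ for $|\theta|\le1$, where $e=(z_+-z_-)/2$. Since $N^T(y)\subset2N_\rho(y)$, Lemma \ref{mac}\,(i) for the set $T$ gives
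\[
E\supset y+\tfrac1{80}(H+\theta e),\qquad|\theta|\le1 .
\]
Consequently, $|E_{[s']}|\gtrsim|T_{[s]}|$ for $|s'-s|\le\delta/160$. For such $s'$ we also have $|T_{[s']}|\le2^{n-1}|T_{[s]}|$, as one sees by taking midpoints with a point of $T$ whose last coordinate is $2s-s'$.

Now $T_{[s']}$ is the intersection of $\Omega_{[s']}$ with a ball. At each of its points, $g(\cdot,s')$ is therefore at least the mean of $f(\cdot,s')$ over $T_{[s']}$. It follows that
\[
\int_{T_{[s']}}f(\cdot,s')\lesssim\int_{E_{[s']}}g(\cdot,s'),\qquad|s'-s|\le\delta/160 .
\]
Integrating in $s'$, we get
\begin{equation}\label{slab}
\int_{T\cap\{|x_n-s|\le\delta/160\}}f\lesssim\int_Eg .
\end{equation}

The points $x$, $y$ and $(x+y)/2$ all lie in $T\subset B(x_0,\sqrt2\rho)$. By Lemma \ref{ball}\,(ii), there is then an integer $k=k(s)\ge1$ such that
\[
x\in\U_\rho(y,2^k)\qquad\text{and}\qquad2^k\simeq|S|/|E| .
\]
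Thus \eqref{slab} implies
\begin{equation}\label{slab2}
\frac1{|S|}\int_{T\cap\{|x_n-s|\le\delta(s)/160\}}f\lesssim2^{-k(s)}\,\cN_{2^{k(s)}}g(x).
\end{equation}
The set $E\subset T$ is symmetric about $y$, so it lies in the slab $|x_n-s|<\delta$. By convexity, $|T|\gtrsim|I|\sup_{s'}|T_{[s']}|$. Hence $|E|\lesssim\delta\,|S|/|I|$, which means that
\begin{equation}\label{kbig}
2^{k(s)}\gtrsim|I|/\delta(s).
\end{equation}

For each $j\ge1$, the part of $J$ where $2^{-j-1}<\delta(s)/|I|\le2^{-j}$ can be covered by at most $C$ intervals $|s'-s|\le\delta(s)/160$ with centers $s$ in that part. We sum \eqref{slab2} over all these centers. By \eqref{kbig}, a given value of $k$ occurs only for $j\le k+C$, thus at most $Ck$ times. The lemma follows.
\end{proof}

\begin{proposition}\label{convex}
If $p>q$, then $\|\M_\Omega f\|_p\lesssim\|f\|_p$ for every open convex set $\Omega\subset\R^n$.
\end{proposition}

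\begin{proof}
We may assume that $\Omega$ is bounded, and we use induction on $n$. The function $g$ in \eqref{defg} satisfies $\|g\|_p\lesssim\|f\|_p$. For $n=2$ this is the one-dimensional maximal theorem, since $p>1$. For $n\ge3$ it follows from the induction hypothesis, since $p>2-2/(n-1)$. Lemma \ref{slice} and \eqref{NVp} now give
\[
\|\M_\Omega f\|_p\lesssim\sum_{k=1}^\infty k^{1+2/p}\,2^{-k(1-q/p)}\,\|g\|_p\lesssim\|f\|_p .\qedhere
\]
\end{proof}

Propositions \ref{convex} and \ref{levels} prove the positive part of Theorem \ref{main}. We end this section with the negative part.

\begin{proposition}
Let $\Omega=\{(x',x_n):|x'|<x_n<1\}$ and $1\le p\le q$. Then $\M_\Omega$ is unbounded on $L^p(\Omega)$.
\end{proposition}

\begin{proof}
By dilation, we may replace $\Omega$ by $R\Omega$ with $R$ large. Let $f=\chi_\Omega$. Take $x\in R\Omega$ with $x_n>2$ and $x_n-|x'|<1$, and put $\beta=1-1/x_n$. The half-space
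\[
H=\big\{w:\ w_n-\beta\ip{x'/|x'|}{w'}<3\big\}
\]
contains $x$ and $\Omega$. A Lorentz transformation of determinant $1$ preserves the cone $\{|w'|<w_n\}$ and maps $H$ onto $\{w_n<3(1-\beta^2)^{-1/2}\}$. Therefore $|H\cap R\Omega|\lesssim x_n^{n/2}$. Remark (3) in Section \ref{s:red} gives $\M_{R\Omega}f(x)\gtrsim x_n^{-n/2}$, so that
\[
\|\M_{R\Omega}f\|_p^p\gtrsim\int_2^Rt^{\,n-2-np/2}\,dt .
\]
For $p\le q$, this tends to infinity with $R$.
\end{proof}

\section{The Bergman projection}\label{s:berg}

In this section $\Omega$ contains no line, so that $v$ is finite. We prove Theorem \ref{bergman} by means of two lemmas. The kernel in the first one is an analogue of Hilbert's matrix. The function $v$ is used in a related way in the study of Hankel operators in \cite{BP}.

\begin{lemma}\label{hilbert}
If $p>q$ and $p'>q$, then all $f,g\ge0$ satisfy
\[
\int_\Omega\int_\Omega\frac{f(y)\,g(y')}{v((y+y')/2)}\,dy\,dy'\lesssim\|f\|_p\,\|g\|_{p'} .
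\]
\end{lemma}

\begin{proof}
Put $G(z)=\Omega\cap(z+3N(z))$. Let $y,y'\in\Omega$ and $m=(y+y')/2$. If $z\in m+\frac12N(m)$, Lemma \ref{mac}\,(ii) shows that $v(z)\simeq v(m)$ and that $y,y'\in G(z)$. Hence
\[
\frac1{v(m)}\lesssim\int_\Omega\chi_{G(z)}(y)\,\chi_{G(z)}(y')\,\frac{dz}{v(z)^2}.
\]
The function $\ell_z$ from Lemma \ref{cap} is positive in $z+N(z)$, and therefore less than $4$ in $G(z)$. That lemma and Remark (3) in Section \ref{s:red} give $\int_{G(z)}f\lesssim v(z)\,\M_\Omega f(z)$. So the double integral is at most $C\int_\Omega\M_\Omega f\,\M_\Omega g$, and we can apply Proposition \ref{convex}.
\end{proof}

Let $\Phi(\xi)=\int_\Omega e^{-\ip\xi w}\,dw$ and $X=\{\Phi<\infty\}$. The Bergman kernel is given by the well-known formula
\begin{equation}\label{kernel}
K(x+iy,x'+iy')=(4\pi)^{-n}\int_Xe^{i\ip\xi{x-x'}/2}\,k_m(\xi)\,d\xi,\qquad k_m(\xi)=\frac{e^{-\ip\xi m}}{\Phi(\xi)},
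\end{equation}
where $m=(y+y')/2$; see \cite{Sa}.

\begin{lemma}\label{kernelL1}
For all $y,y'\in\Omega$,
\[
\int_{\R^n}|K(x+iy,iy')|\,dx\lesssim\frac1{v((y+y')/2)} .
\]
\end{lemma}

\begin{proof}
For $\xi\in X$, the sets $\Omega\cap\{\ip\xi\cdot<t\}$ have finite measure and are thus bounded. So $\ip\xi\cdot$ has a minimum in $\overline\Omega$, at some point $w_\xi$. Define
\[
h_\xi(w)=\ip\xi{w-w_\xi},\qquad Q_\xi=\{w\in\Omega:h_\xi(w)<1\},\qquad\|\eta\|_\xi=\sup_{w,w'\in Q_\xi}|\ip\eta{w-w'}| .
\]
Dilating about $w_\xi$, we find that for $w\in\Omega$ and $A\ge1$
\begin{equation}\label{growth}
|\ip\eta{w-w_\xi}|\le\|\eta\|_\xi\,(1+h_\xi(w)),\qquad|\Omega\cap\{h_\xi<A\}|\le A^n|Q_\xi| .
\end{equation}
If $\|\eta\|_\xi\le1/4$, it follows that $\xi+\eta\in X$ and that in $\Omega$
\begin{equation}\label{slow}
\tfrac34h_\xi-\tfrac14\le h_{\xi+\eta}\le\tfrac54h_\xi+\tfrac12 .
\end{equation}
In particular, $\|\cdot\|_{\xi+\eta}\simeq\|\cdot\|_\xi$. Thus the norms $4\|\cdot\|_\xi$ form a slowly varying metric in the open set $X$.

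By \cite[Theorem 1.4.10]{H}, there are points $\xi_j\in X$ such that the sets $D_j=\{\xi:\|\xi-\xi_j\|_{\xi_j}<1/4\}$ cover $X$ with overlap at most $C$. The same theorem provides a partition of unity $\chi_j\in C_0^\infty(D_j)$ in $X$, whose derivatives of order at most $n+1$ along $\|\cdot\|_{\xi_j}$-unit vectors are bounded by $C$.

For $\xi\in D_j$, we write
\[
k_m(\xi)=e^{-\ip\xi{m-w_{\xi_j}}}\Big/\int_\Omega e^{-\ip\xi{w-w_{\xi_j}}}\,dw ,
\]
and consider derivatives of the same kind. By \eqref{growth}, the numerator and its derivatives are at most $Ce^{-h_{\xi_j}(m)/2}$. The denominator is at least $c|Q_{\xi_j}|$, and its derivatives are at most $C|Q_{\xi_j}|$.

The $L^1$ norm of a Fourier transform is invariant under affine changes of variable, so we may normalize $D_j$ by (F1). Using then (F3) and \eqref{slow}, we get
\[
\|\widehat{\chi_jk_m}\|_1\lesssim\frac{e^{-h_{\xi_j}(m)/2}}{|Q_{\xi_j}|}\lesssim\int_{D_j}e^{-2h_\xi(m)/5}\,d\xi .
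\]
Finally, $h_\xi(m)=\sup_{w\in\Omega}\ip\xi{m-w}$ is the gauge of the set $-(\Omega-m)^\circ$, evaluated at $\xi$. Summation in $j$ thus gives the bound $C|(\Omega-m)^\circ|$, which is at most $C/v(m)$ by Lemma \ref{cap}. In view of \eqref{kernel}, this is the desired estimate.
\end{proof}

The kernel \eqref{kernel} depends on $x$ and $x'$ only through $x-x'$. For $F\in L^p(T_\Omega)$, Young's inequality and Lemma \ref{kernelL1} therefore imply
\[
\|P^+F(\cdot+iy)\|_{L^p(\R^n)}\lesssim\int_\Omega\frac{\|F(\cdot+iy')\|_{L^p(\R^n)}}{v((y+y')/2)}\,dy' .
\]
The assumption on $p$ in Theorem \ref{bergman} says precisely that $p>q$ and $p'>q$. The theorem now follows from Lemma \ref{hilbert} and duality.

\end{document}
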